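\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{hyp}{Hypothesis}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\hh}{\mathtt{h}}
\newcommand{\pp}{\mathtt{p}}
\newcommand{\reach}[1]{\xrightarrow{\ #1\ }}

\begin{document}

\title{\bf Exact controllability of gravity-capillary water waves\\ with large data in arbitrarily short time}
\author{Claude}
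\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the gravity-capillary water waves equations on the circle can be driven exactly from any sufficiently regular state to any other, in any positive time, by a pressure applied to an arbitrarily small part of the surface. The states may be of any size. On tori of higher dimension we obtain, for smooth states, approximate controllability from any open set and exact controllability under the geometric control condition. Short and strong pulses act on the rest of the surface through the quadratic term of the Bernoulli law. Paradifferential changes of coordinates which need no smallness give energy estimates along these pulses, and turn a localized damping into one with constant coefficients.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper concerns the control of the water waves system
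\begin{equation}\label{WW}
\left\{\begin{aligned}
&\del_t\eta=G(\eta)\psi,\\
&\del_t\psi=-g\eta+\kappa(\eta)+Q(\eta,\psi)-P,
\end{aligned}\right.\qquad x\in\T^d:=(\R/2\pi\Z)^d,
\end{equation}
where
\begin{equation}\label{Q}
\kappa(\eta):={\rm div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}},\qquad
Q(\eta,\psi):=-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{equation}
It describes an incompressible, irrotational, inviscid fluid filling $\{-\hh<y<\eta(t,x)\}$, with depth $\hh\in(0,\infty]$ and gravity $g>0$. The surface tension is positive, and is normalized to $1$ by a scaling of time. The velocity potential $\phi$ is the harmonic function equal to $\psi$ on the surface and such that $\del_y\phi=0$ at $y=-\hh$ (or $\nabla_{x,y}\phi\to0$ as $y\to-\infty$). The Dirichlet-Neumann operator is
$G(\eta)\psi:=(\del_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$.
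The control is the external pressure $P(t,x)\in\R$, which must be supported in a given open set $\omega\subset\T^d$.

The mean of $\eta$ is conserved and we set it to zero. We denote by $H^s$ the Sobolev spaces on $\T^d$, and by $H^s_0$ their subspaces of functions with zero mean. The real valued unknown $u=(\eta,\psi)$ is taken in
\begin{equation}\label{spaces}
\HH^s:=H_0^{s+\frac12}\times H^s,\qquad \OO^s:=\{(\eta,\psi)\in\HH^s:\ \min\eta>-\hh\},\qquad \OO^\infty:=\bigcap_s\OO^s,
\end{equation}
and $\|\cdot\|_s$ is the norm of $\HH^s$. Adding a constant to $\psi$ changes neither the velocity field nor the equations. We write $u\equiv v$ if $u-v=(0,c)$ with $c\in\R$, that is, if $u$ and $v$ are the same state of the fluid. The question is which waves can be generated, or brought to rest, by blowing on $\omega$.

Linearized models were studied by Reid and Russell \cite{RR} and by Reid \cite{Reid}. For the full system with $d=1$, Alazard, Baldi and Han-Kwan \cite{ABH} proved exact controllability in any time and from any $\omega$, for \emph{sufficiently small} initial and final data. Zhu \cite{Zhu} extended this theorem to higher dimension, again for small data, under Hypothesis \ref{gcc} below. Alazard \cite{Al} proved decay of the energy under a localized pressure feedback, for solutions which are assumed to stay regular. Smallness is also required in the controllability results for quasi-linear Schr\"odinger equations \cite{BHM}, \cite{IN}.

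Large data have been treated for semi-linear dispersive equations. One method combines stabilization with local control and takes a long time, see \cite{DGL}, \cite{Lau}, \cite{Loy}. It relies on global well-posedness in the energy space, which is not available for \eqref{WW}. Results in short time are known when the control consists of finitely many profiles acting on the whole domain, see \cite{DN}, \cite{BP}, \cite{BDP}, \cite{Ner}. To our knowledge, the controllability of water waves of large amplitude was open, even in the approximate sense and in long time.

Our first theorem removes the smallness assumption of \cite{ABH}.

\begin{theo}[{\bf Exact controllability on the circle}]\label{main1}
Let $d=1$, $T>0$, and let $\omega\subset\T$ be open and nonempty. For every $s$ large enough and all $u_0,u_1\in\OO^s$ there is a pressure $P\in L^\infty(0,T;H^{s-\frac12})$, supported in $[0,T]\times\omega$, such that \eqref{WW} has a unique solution
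$u\in C^0([0,T];\OO^s)$ with $u(0)=u_0$, and this solution satisfies $u(T)\equiv u_1$.
\end{theo}

The central step of the proof works in every dimension.

\begin{theo}[{\bf Approximate controllability}]\label{main2}
Let $d\geq1$, $T>0$, and let $\omega\subset\T^d$ be open and nonempty. For all $u_0,u_1\in\OO^\infty$, $s\geq0$ and $\delta>0$ there are $P\in C_c^\infty((0,T)\times\omega)$ and $c\in\R$ such that \eqref{WW} has a smooth solution on $[0,T]$ with
\[
u(0)=u_0,\qquad \|u(T)+(0,c)-u_1\|_s<\delta .
\]
\end{theo}

To reach the target exactly in higher dimension we use the same assumption as in the small data theory.

\begin{hyp}[{\bf Geometric control}]\label{gcc}
Every geodesic of the flat torus $\T^d$ meets $\omega$.
\end{hyp}

\begin{theo}[{\bf Exact controllability on tori}]\label{main3}
Let $d\geq1$, $T>0$, and assume Hypothesis \ref{gcc}. For every $s$ large enough and all $u_0,u_1\in\OO^\infty$ the conclusion of Theorem \ref{main1} holds, with $P\in L^\infty(0,T;H^s)$.
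\end{theo}

Let us comment on these statements. The slopes and the velocities of $u_0,u_1$ are arbitrary, and the uncontrolled solution need not exist up to time $T$. The controlled surface remains a graph and never touches the bottom. Hypothesis \ref{gcc} involves only the flat metric: nothing is asked of the geodesics of the initial and final surfaces. On the other hand, we have no bound on the size of $P$, and the proof does not cover the case of zero surface tension. The small data theorems of \cite{ABH}, \cite{Zhu} are used in the last step of Theorems \ref{main1} and \ref{main3}; Theorem \ref{main2} does not depend on them.

\subsection{Functional setting and ideas of the proof}

We write \eqref{WW} as
\begin{equation}\label{X}
\del_tu=X(u)-(0,P),\qquad X(u):=\big(G(\eta)\psi,\ -g\eta+\kappa(\eta)+Q(\eta,\psi)\big),
\end{equation}
and we call \emph{free} the solutions with $P=0$. The system is reversible: it is invariant under
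\begin{equation}\label{rev}
(\eta,\psi,P)(t)\mapsto(\eta,-\psi,P)(T-t).
\end{equation}
We fix a large $s_0\geq d+10$, depending only on $d$, and set $s_1:=2s_0$. The set $\OO^\infty$ carries the $C^\infty$ topology, and $(\cdot,\cdot)$ is the scalar product of $L^2$. We shall consider surfaces such that
\begin{equation}\label{R}
\|\eta\|_{H^{s_0}}\leq R,\qquad \hh+\min\eta\geq 1/R,
\end{equation}
with $R$ arbitrarily large, and we put $\pp:=\|\psi\|_{H^{s_0}}$. \emph{Constants called $C$ depend on $R$ and on the Sobolev indices, but never on $\psi$.} Constants called $K$ may also depend on quantities specified each time.

\medskip
\emph{First step: acting at a distance.} A short pulse of pressure adds to $\psi$ any $\varphi\in C_c^\infty(\omega)$ and hardly moves the surface. We add $\varphi/\e$, let the fluid evolve freely for a time $\e^2$, and subtract $\varphi/\e$. As $\e\to0$ the net effect is
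\[
(\eta,\psi)\longmapsto(\eta,\psi+Q(\eta,\varphi)),\qquad\text{and}\qquad
Q(\eta,\varphi)=\frac{(G(\eta)\varphi)^2}{2(1+|\nabla\eta|^2)}\quad\text{outside }{\rm supp}\,\varphi .
\]
Since $G(\eta)$ is nonlocal, $G(\eta)\varphi$ can approximate any function outside $\omega$. Thus any positive function can be added to $\psi$. Constants being irrelevant, any function can. Alternating these operations with free motion, we imitate a pressure acting on the whole surface, and such a pressure makes the surface follow any prescribed path.

Generating new directions by large controls and a quadratic term is the method of Agrachev and Sarychev \cite{AS}. We use it in the scaling form of \cite{GHM}, \cite{DN}, \cite{BDP}, together with a product formula as in \cite{BP}. In finite dimension $Q$ corresponds to the symmetric product of \cite{LM}. The density property of $G(\eta)$ is an analogue of the Runge theorem of \cite{GSU} for the fractional Laplacian; harmonic approximation was used to control perfect fluids in \cite{GH}.

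\medskip
\emph{Second step: estimates for large data.} The system is quasi-linear and the velocities above are of size $1/\e$. We follow the strategy by which Feola and Iandoli \cite{FI} solved the Cauchy problem for quasi-linear Schr\"odinger equations with large data, building on \cite{AB}, \cite{BD}. One paralinearizes the equation and conjugates it by explicit changes of coordinates, whose existence rests on ellipticity and not on smallness. For \eqref{WW} the paralinearization and the first change of coordinates are those of \cite{AM}, \cite{ABZ}, \cite{dPN}. We check that the size of $\psi$ enters the growth of the resulting energy only through $\int\pp^2dt$. In the first step this integral stays bounded as $\e\to0$.

\medskip
\emph{Third step: data of finite regularity.} The limits above lose derivatives, so we must first drive the datum to a $C^\infty$ state. For $d=1$ we use the feedback $P=2\chi|D|^{1/2}\psi$, where
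\begin{equation}\label{chi}
\chi\in C_c^\infty(\omega),\qquad \chi\geq0,\qquad \int_\T\chi\,dx>0,
\end{equation}
is fixed once and for all. In a complex unknown $z$, a model for the closed loop system is
\[
\del_tz+\ii\,\mathtt c(x)|D|^{\frac32}z+\chi(x)|D|^{\frac12}(z-\bar z)=0,\qquad \mathtt c>0 .
\]
We apply the two transformations used in \cite{FI} at the subprincipal order. The first removes $\bar z$. The second, a multiplication by an exponential, replaces $\chi(x)$ by the constant $\mathtt m=\int\chi\mathtt c^{-1}/\int\mathtt c^{-1}$. In \cite{FI} the structure of the equation makes the term left by this procedure conservative. Here it is $\mathtt m|D|^{1/2}$ with $\mathtt m>0$, so the equation becomes parabolic on the whole circle, whatever the size of the wave. For smoothing by localized damping in linear and semi-linear equations see \cite{Alo}, \cite{LR}.

\section{The Dirichlet-Neumann operator}

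We use the vertical and horizontal velocities at the surface,
\[
B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V:=\nabla\psi-B\nabla\eta ,
\]
which are linear in $\psi$. The following facts are classical, see \cite[Chapter 3 and Appendix A]{Lan}. Here and in the next two sections we state on $\T^d$ some results which the references prove on $\R^d$; the proofs are the same.

\begin{prop}[{\bf Basic properties}]\label{DN}
\begin{itemize}
\item[(i)] For $s>d/2+2$ the map $\eta\mapsto G(\eta)$ is smooth from $\{\eta\in H^s:\min\eta>-\hh\}$ to $\mathcal L(H^s,H^{s-1})$. It is bounded, with each of its derivatives, on the bounded sets on which $\hh+\min\eta$ is bounded away from zero.
\item[(ii)] $G(\eta)$ is symmetric and $G(\eta)1=0$. If $\eta$ is smooth, it is an elliptic pseudo-differential operator of order one, and an isomorphism from $H^s_0$ to $H^{s-1}_0$ for every $s$.
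\item[(iii)] One has $dG(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-{\rm div}(V\zeta)$.
\item[(iv)] Under \eqref{R}, for real functions $w,\zeta$ and a real vector field $W$,
\begin{gather*}
C^{-1}\||D|^{\frac12}w\|_{L^2}^2\leq(G(\eta)w,w)\leq C\||D|^{\frac12}w\|^2_{L^2},\\
|(dG(\eta)[\zeta]w,w)|+|(G(\eta)w,W\cdot\nabla w)|\leq C(\|\zeta\|_{H^{s_0}}+\|W\|_{H^{s_0}})\|w\|^2_{H^{1/2}} .
\end{gather*}
\end{itemize}
\end{prop}

In particular $X:\OO^s\to\HH^{s-\frac32}$ is smooth for $s\geq s_0$, and $\|B\|_{H^{s_0-1}}+\|V\|_{H^{s_0-1}}\leq C\pp$. The next lemma expresses the nonlocal character of $G(\eta)$.

\begin{lemma}[{\bf Runge property}]\label{runge}
Let $\eta$ be smooth with $\min\eta>-\hh$. Let $O\subset\T^d$ be open and nonempty, and let $\rho\in C^\infty(\T^d;\R)$ vanish on $O$. For every $f\in C^\infty(\T^d;\R)$ there are $\varphi_n\in C_c^\infty(O;\R)$ such that $\rho\,G(\eta)\varphi_n\to\rho f$ in $C^\infty(\T^d)$.
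\end{lemma}

\begin{proof}
Let $\Lambda$ be a real distribution which annihilates $\rho\,G(\eta)\varphi$ for all $\varphi\in C_c^\infty(O)$. By the Hahn-Banach theorem it suffices to show that $v:=\rho\Lambda$ is zero. We have $v=0$ in $O$ and, since $G(\eta)$ is symmetric, $G(\eta)v=0$ in $O$.

The fluid domain is smooth, so the boundary value problem which defines the potential can be solved with the distribution $v$ as Dirichlet datum. The solution $\phi$ has trace $v$ and conormal derivative $G(\eta)v$, and it is smooth up to the surface wherever $v$ is smooth (see \cite[Chapter 2]{LiMa}). Hence $\phi$ and $\nabla_{x,y}\phi$ vanish on the part of the surface which lies above $O$. The extension of $\phi$ by zero across this part is harmonic and vanishes on an open set. The fluid domain being connected, $\phi=0$ by analyticity. Thus $v=0$.
\end{proof}

\begin{lemma}[{\bf Uniqueness}]\label{uniq}
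Let $P\in L^\infty(0,T;H^{s_1-\frac12})$. Two solutions $u,\tilde u\in C^0([0,T];\OO^{s_1})$ of \eqref{X} with the same initial datum coincide.
\end{lemma}

\begin{proof}
Here $K$ depends on $u,\tilde u,P$. The difference $v=(\zeta,\varphi):=\tilde u-u$ solves $\del_tv=dX(u)v+\varrho$. The set $\OO^{s_0}$ is convex, so Taylor's formula and interpolation give
\[
\|\varrho\|_{1/2}\leq K\|v\|_{s_0}^2\leq K\|v\|_{1/2}\|v\|_{s_1}\leq K\|v\|_{1/2}.
\]
Regard $Q$ as a function of $\nabla\psi$, $\nabla\eta$ and $G(\eta)\psi$. Its partial derivatives are $-V$, $BV$ and $B$. By Proposition \ref{DN}(iii), setting $w:=\varphi-B\zeta$ we obtain
\[
\del_t\zeta=G(\eta)w-{\rm div}(V\zeta)+\varrho_1,\qquad
\del_tw=-L\zeta-V\cdot\nabla w-a\zeta+\varrho_2-B\varrho_1 .
\]
Here $a:=g+\del_tB+V\cdot\nabla B$ is bounded in $W^{1,\infty}$, and $L:=-d\kappa(\eta)=-{\rm div}(S\nabla\,\cdot\,)$, where the matrix $S=S(\nabla\eta)$ is symmetric and positive definite. Since $\zeta$ has zero mean,
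\[
E:=(L\zeta,\zeta)+(G(\eta)w,w)+\Big(\int_{\T^d}w\,dx\Big)^2
\]
is equivalent to $\|v\|^2_{1/2}$. In $E'$ the terms $\pm2(L\zeta,G(\eta)w)$ cancel. Integration by parts bounds $((\del_tL)\zeta,\zeta)$ and $(L\zeta,{\rm div}(V\zeta))$ by $K\|\zeta\|_{H^1}^2$, and $\int\del_tw\,dx$ by $K\sqrt E$. The other terms are bounded by $KE$, thanks to Proposition \ref{DN}(iv) and the estimate of $\varrho$. Hence $E'\leq KE$, and $E=0$.
\end{proof}

\section{Paradifferential calculus}

A \emph{symbol of order $m$} is a function $a(x,\xi)$, smooth in $\xi\neq0$, whose seminorms
\[
\sup_{|\xi|\geq1/2}|\xi|^{|\alpha|-m}\|\del_\xi^\alpha a(\cdot,\xi)\|_{W^{2,\infty}(\T^d)}
\]
are all finite. Let $\chi_0\in C_c^\infty(\R^d;\R)$ be even, equal to $1$ near the origin, and of small support. We set
\[
T_av:=\sum_{k\in\Z^d}\ \sum_{j\in\Z^d\setminus\{0\}}\chi_0\Big(\frac{k-j}{|j|}\Big)\,\hat a(k-j,j)\,\hat v(j)\,e^{\ii k\cdot x}.
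\]
One has $[\del_{x_j},T_a]=T_{\del_{x_j}a}$. If $a\in C^\infty(\T^d)$, then $a-T_a$ is smoothing. An operator has \emph{order $m$} if it is bounded from $H^r$ to $H^{r-m}$ for every $r$. We write $\{a,b\}:=\del_\xi a\cdot\del_xb-\del_xa\cdot\del_\xi b$. For the following rules see \cite{Met}.

\begin{prop}[{\bf Symbolic calculus}]\label{calc}
Let $a,b$ be symbols of orders $m,m'$. The operators
\[
T_a,\qquad T_a^*-T_{\bar a},\qquad T_aT_b-T_{ab},\qquad \ii[T_a,T_b]-T_{\{a,b\}}
\]
have orders $m$, $m-1$, $m+m'-1$ and $m+m'-2$ respectively. Their norms are bounded linearly (for the last two, bilinearly) by finitely many seminorms of the symbols.
\end{prop}

Suppose that $a$ is the sum of a symbol $a_0\geq c|\xi|^m$ of order $m$, with $c>0$, and a symbol of order $m-1$. Composing with $T_{1/a_0}$ and interpolating, one gets the elliptic estimate
\begin{equation}\label{ell}
\|v\|_{H^{r+m}}\lesssim\|T_av\|_{H^r}+\|v\|_{L^2},
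\end{equation}
with a constant depending only on $r$, $m$, $c$ and the seminorms.

\section{Paralinearization of the equations}

Following \cite{AM} we introduce the good unknown $U:=\psi-T_B\eta$. For $v=(v_1,v_2)\in\HH^s$ we set
\[
\NN_s(u;v):=\|v_1\|_{H^{s+\frac12}}+\|v_2-T_Bv_1\|_{H^s},\qquad \NN_s:=\NN_s(u;u)=\|\eta\|_{H^{s+\frac12}}+\|U\|_{H^s}.
\]
For bounded $\pp$ the norm $\NN_s(u;\cdot)$ is equivalent to $\|\cdot\|_s$. In general
\begin{equation}\label{psiU}
\|\psi\|_{H^s}\leq\|U\|_{H^s}+C\pp\|\eta\|_{H^s}\leq C(1+\pp)\NN_s .
\end{equation}

\begin{de}
We denote by $\Sigma^m$ the class of symbols $a=a_0+a_1$ with the following properties: $a_0>0$ is a smooth function of $(\nabla\eta,\xi)$, homogeneous of degree $m$ in $\xi$; $a_1$ is a smooth function of $(\nabla\eta,\nabla^2\eta,\xi)$, homogeneous of degree $m-1$ in $\xi$; and $T_a$ maps real functions to real functions.
\end{de}

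The next statement is due to Alazard and M\'etivier \cite{AM} and to Alazard, Burq and Zuily \cite[Sections 3 and 4]{ABZ}. For the tame form of the estimates see de Poyferr\'e and Nguyen \cite{dPN}. No smallness is involved.

\begin{prop}[{\bf Paralinearization and symmetrizer}]\label{ABZ}
There are $\lambda\in\Sigma^1$, $\ell\in\Sigma^2$, $p\in\Sigma^{1/2}$, $q\in\Sigma^0$ and $\gamma\in\Sigma^{3/2}$, with
\[
\gamma_0=\Big(|\xi|^2-\frac{(\nabla\eta\cdot\xi)^2}{1+|\nabla\eta|^2}\Big)^{3/4},
\]
such that the following holds for $s\geq s_0$ and $u\in\OO^s$ satisfying \eqref{R}.
\begin{itemize}
\item[(i)] Define $f_1,f_2,f_3$ by
\begin{gather*}
G(\eta)\psi=T_\lambda U-T_V\cdot\nabla\eta+f_1,\qquad \kappa(\eta)=-T_\ell\eta+f_2,\\
Q(\eta,\psi)=-T_V\cdot\nabla\psi+T_BT_V\cdot\nabla\eta+T_BG(\eta)\psi+f_3 .
\end{gather*}
If $\pp\leq1$, then $\|f_1\|_{H^{s+\frac12}}+\|f_2\|_{H^s}+\|f_3\|_{H^s}\leq C\|u\|_s$.
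\item[(ii)] The operators $T_pT_\lambda-T_\gamma T_q$ and $T_\gamma-T_\gamma^*$ have order $0$, and $T_qT_\ell-T_\gamma T_p$ has order $1/2$, with norms at most $C$.
\end{itemize}
\end{prop}

We need the dependence on a large $\psi$. The remainders $f_1,f_2,f_3$ are homogeneous in $\psi$ of degrees $1,0,2$. We apply item (i) to $(\eta,\psi/(1+\pp))$, whose norm is at most $C\NN_s$ by \eqref{psiU}. This gives, for every $\psi$,
\begin{equation}\label{rem}
\|f_1\|_{H^{s+\frac12}}+\|G(\eta)\psi\|_{H^{s-1}}\leq C(1+\pp)\NN_s,\qquad
\|f_2\|_{H^s}+\|f_3\|_{H^s}\leq C(1+\pp)^2\NN_s .
\end{equation}

To treat several limits at once we consider the more general system
\begin{equation}\label{gen}
\del_tu=\theta(t)X(u)+F,\qquad F=(F_1,F_2),\qquad 0\leq\theta(t)\leq2,
\end{equation}
with $\theta$ piecewise constant. A solution is called \emph{regular} if it takes values in $\OO^\infty$ and is locally Lipschitz in time with values in every $\HH^k$. We put
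\[
\mathfrak a:=1+\pp^2+\|F_1\|^2_{H^{s_0}}+\|F_2\|_{H^{s_0}} .
\]

\begin{lemma}[{\bf Paralinearization of the system}]\label{para}
Let $s\geq s_0$ and let $u$ be a regular solution of \eqref{gen} satisfying \eqref{R}. Then
\begin{equation}\label{parasys}
\begin{aligned}
\del_t\eta&=\theta\,(T_\lambda U-T_V\cdot\nabla\eta)+F_1+r_1,\\
\del_tU&=\theta\,(-T_\ell\eta-T_V\cdot\nabla U)+F_2-T_BF_1+r_2,
\end{aligned}
\qquad \|r_1\|_{H^{s+\frac12}}+\|r_2\|_{H^s}\leq C\mathfrak a\NN_s .
\end{equation}
Moreover, for each $a\in\Sigma^m$ the operator $T_{\del_ta}$ has order $m$ and norm at most $C\mathfrak a$.
\end{lemma}

\begin{proof}
By \eqref{gen} and Proposition \ref{DN}(i),
\[
\|\del_t\eta\|_{H^{s_0-2}}\leq C\pp+\|F_1\|_{H^{s_0}},\qquad \|\del_t\psi\|_{H^{s_0-2}}\leq C\mathfrak a .
\]
This proves the last assertion. Since $B$ is linear in $\psi$, it also gives
\[
\|\del_tB\|_{H^{s_0-3}}\leq C\big(\pp\|\del_t\eta\|_{H^{s_0-2}}+\|\del_t\psi\|_{H^{s_0-2}}\big)\leq C\mathfrak a .
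\]
Insert the formulas of Proposition \ref{ABZ}(i) in \eqref{gen} and in $\del_tU=\del_t\psi-T_B\del_t\eta-T_{\del_tB}\eta$. We get \eqref{parasys} with $r_1=\theta f_1$ and
\[
r_2=\theta\big(-g\eta+f_2+f_3+[T_B,T_V\cdot\nabla]\eta\big)-T_{\del_tB}\eta .
\]
The commutator has order $0$ and norm at most $C\pp^2$. We conclude by \eqref{rem}.
\end{proof}

\section{Regularization}

Besides \eqref{gen} we consider, for $d=1$ and $\chi$ as in \eqref{chi}, the damped system
\begin{equation}\label{damp}
\del_tu=X(u)-(0,2\chi|D|^{\frac12}\psi)+F .
\end{equation}
All our a priori estimates come from the next theorem.

\begin{theo}[{\bf Regularization}]\label{reg}
For $s\geq s_0$ and $u\in\OO^{s_0}$ there are $\R$-linear operators $A_s(u)$ and, if $d=1$, $\tilde A_s(u)$, from $\HH^s$ to $L^2(\T^d;\mathbb C^3)$, which depend continuously on $u\in\OO^{s_0}$ in the operator norm. Under \eqref{R} they have the following properties.
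\begin{itemize}
\item[(i)] If $A$ is either of them, then, with $K=K(s,R,\pp)$,
\begin{equation}\label{equiv}
C^{-1}\NN_s(u;v)\leq\|Av\|_{L^2}\leq C\NN_s(u;v),\qquad {\rm Re}\,(A\Delta v,Av)\leq K\|v\|_s^2,\qquad v\in\HH^{s+2}.
\end{equation}
\item[(ii)] Along a regular solution of \eqref{gen}, the energy $E_s:=\|A_s(u)u\|_{L^2}^2$ satisfies
\begin{equation}\label{en1}
E_s'\leq C\mathfrak aE_s+2\,{\rm Re}\,(A_s(u)F,A_s(u)u).
\end{equation}
\item[(iii)] Along a regular solution of \eqref{damp}, the energy $\tilde E_s:=\|\tilde A_s(u)u\|^2_{L^2}$ satisfies
\begin{equation}\label{en2}
\tilde E_s'+C^{-1}\tilde E_{s+\frac14}\leq K\tilde E_s+2\,{\rm Re}\,(\tilde A_s(u)F,\tilde A_s(u)u),
\end{equation}
where $K$ depends only on $s$, $R$ and on bounds for $\|u\|_{s_0+1}$ and $\|F\|_{s_0}$.
\end{itemize}
\end{theo}

The proof uses three changes of coordinates. Throughout this section $u$ is a regular solution satisfying \eqref{R}, and $s\geq s_0$.

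\subsection{Diagonalization at the highest order}

Set
\[
\MM v:=T_pv_1+\ii\,T_q(v_2-T_Bv_1),\qquad z:=\MM u=T_p\eta+\ii\,T_qU,\qquad
\DD:=\del_t+\theta\,(T_V\cdot\nabla+\ii\,T_\gamma).
\]

\begin{lemma}\label{step1}
If $u$ solves \eqref{gen}, then $\|\DD z-\MM F\|_{H^s}\leq C\mathfrak a\NN_s$.
\end{lemma}

\begin{proof}
Apply $T_p$ to the first equation of \eqref{parasys} and $\ii T_q$ to the second, and add. By Proposition \ref{ABZ}(ii),
\[
\|T_pT_\lambda U-\ii\,T_qT_\ell\eta+\ii\,T_\gamma z\|_{H^s}\leq C\NN_s .
\]
The commutators of $T_p$ and of $T_q$ with $\del_t+\theta T_V\cdot\nabla$ have orders $1/2$ and $0$, and norms at most $C\mathfrak a$, by Lemma \ref{para} and Proposition \ref{calc}.
\end{proof}

\subsection{Diagonalization of the damping}

In this subsection and the next one $d=1$, $\theta=1$, and $u$ solves \eqref{damp}. We write $f\approx f'$ if $\|f-f'\|_{H^s}\leq K\|u\|_s$, with $K$ as in Theorem \ref{reg}(iii). We have
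\[
\gamma_0=\mathtt c\,|\xi|^{\frac32},\qquad \mathtt c:=(1+\eta_x^2)^{-\frac34}\in[C^{-1},1].
\]
Define
\[
b:=\chi\,|\xi|^{\frac12},\qquad \mu:=\frac{\ii\,b}{2\gamma_0},\qquad
\MM_1v:=\MM v+T_\mu\overline{\MM v},\qquad z_1:=\MM_1u .
\]
The symbol $\mu$ has order $-1$.

\begin{lemma}\label{step2}
One has $\DD z_1\approx-T_bz_1+\MM_1F$.
\end{lemma}

\begin{proof}
Since $\eta$ has half a derivative more than $\psi$, we have $\chi|D|^{1/2}\psi\approx T_b\psi\approx T_bU$. Moreover $T_qT_bU\approx T_bT_qU$ and $2\ii\,T_qU=z-\bar z$. Lemma \ref{step1}, applied with the forcing $F-(0,2\chi|D|^{1/2}\psi)$, therefore gives
\begin{equation}\label{zeq}
\DD z\approx-T_b(z-\bar z)+\MM F .
\end{equation}
The operators $T_V,T_\gamma,T_b$ preserve real functions. Conjugating \eqref{zeq} we get
\[
(\del_t+T_V\del_x)\bar z\approx\ii\,T_\gamma\bar z+T_b(z-\bar z)+\overline{\MM F}.
\]
Both $T_\mu T_b$ and $[\del_t+T_V\del_x,T_\mu]$ have negative order, and $2\ii\mu\gamma_0=-b$. Hence
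\[
\DD T_\mu\bar z\approx\ii\,(T_\mu T_\gamma+T_\gamma T_\mu)\bar z+T_\mu\overline{\MM F}\approx-T_b\bar z+T_\mu\overline{\MM F}.
\]
Add this to \eqref{zeq} and use $T_bz\approx T_bz_1$.
\end{proof}

\subsection{Reduction of the damping to constant coefficients}

Set
\begin{equation}\label{mm}
\mathtt m(t):=\frac{\int_\T\chi\,\mathtt c^{-1}dx}{\int_\T\mathtt c^{-1}dx}\geq C^{-1},\qquad
\sigma:=\frac23\,\del_x^{-1}\Big(\frac{\chi-\mathtt m}{\mathtt c}\Big),\qquad
\mathtt e:=\exp(\sigma\,{\rm sign}\,\xi).
\end{equation}
By the choice of $\mathtt m$ the function $(\chi-\mathtt m)/\mathtt c$ has zero mean, so $\sigma$ is well defined and periodic. Let $\MM_2:=T_{\mathtt e}\MM_1$ and $z_2:=\MM_2u$.

\begin{lemma}\label{step3}
One has $\DD z_2\approx-\mathtt m\,|D|^{\frac12}z_2+\MM_2F$.
\end{lemma}

\begin{proof}
The symbols $\mathtt e$ and $\del_t\mathtt e$ have order $0$. By Proposition \ref{calc}, the operator $[\DD,T_{\mathtt e}]-T_{\{\gamma_0,\mathtt e\}}$ has order $0$ and norm at most $K$. Lemma \ref{step2} then gives
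$\DD z_2\approx T_{\{\gamma_0,\mathtt e\}-b\mathtt e}\,z_1+\MM_2F$. By \eqref{mm},
\[
\{\gamma_0,\mathtt e\}-b\,\mathtt e=\Big(\frac32\,\mathtt c\,\sigma_x-\chi\Big)|\xi|^{\frac12}\mathtt e=-\mathtt m\,|\xi|^{\frac12}\mathtt e .
\]
Finally $T_{|\xi|^{1/2}\mathtt e}\,z_1\approx|D|^{1/2}z_2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{reg}}]
As in \cite{ABZ}, we measure regularity with the symbol $\beta:=\gamma_0^{2s/3}\in\Sigma^s$. Define
\[
A_s(u)v:=(T_\beta\MM v,\ v_1,\ v_2-T_Bv_1),\qquad \tilde A_s(u)v:=(T_\beta\MM_2v,\ v_1,\ v_2-T_Bv_1).
\]
Continuity in $u$ follows from Proposition \ref{calc}.

(i) The symbols $\beta,p,q,\mathtt e,\mu$ depend only on $\eta$. The first four are elliptic, and $\mu$ has order $-1$. The real and imaginary parts of $\MM v$ are $T_pv_1$ and $T_q(v_2-T_Bv_1)$. So the equivalence of norms follows from \eqref{ell} and interpolation. Next, the operators $A_j:=[\del_{x_j},A]$ and $A_{jj}:=[\del_{x_j},A_j]$ are obtained by differentiating the symbols in $x$, and they map $\HH^s$ to $L^2$ with norm at most $K$. Since $A\del_{x_j}^2=\del_{x_j}^2A-2\del_{x_j}A_j+A_{jj}$,
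\[
{\rm Re}\,(A\del_{x_j}^2v,Av)=-\|\del_{x_j}Av\|_{L^2}^2+2\,{\rm Re}\,(A_jv,\del_{x_j}Av)+{\rm Re}\,(A_{jj}v,Av)\leq K\|v\|_s^2 .
\]

(ii) Since $\{\beta,\gamma_0\}=0$, the commutator $[\DD,T_\beta]$ has order $s$ and norm at most $C\mathfrak a$. The symmetric part of $T_V\cdot\nabla+\ii T_\gamma$ has order $0$ and norm at most $C(1+\pp)$. Therefore every regular function $Z$ satisfies
\begin{equation}\label{basic}
\frac{d}{dt}\|T_\beta Z\|^2_{L^2}\leq C\mathfrak a\|Z\|_{H^s}^2+2\,{\rm Re}\,(T_\beta\DD Z,T_\beta Z).
\end{equation}
On the other hand \eqref{parasys} gives directly
\begin{equation}\label{low}
\frac d{dt}\big(\|\eta\|^2_{L^2}+\|U\|_{L^2}^2\big)\leq C\mathfrak a\NN_s^2+2(F_1,\eta)+2(F_2-T_BF_1,U).
\end{equation}
Take $Z=z$ in \eqref{basic}, use Lemma \ref{step1}, and add \eqref{low}. This is \eqref{en1}.

(iii) Take $Z=z_2$ and use Lemma \ref{step3}. The damping contributes at most $K\|u\|_s^2$ to \eqref{low}, and $[T_\beta,|D|^{1/2}]$ has order $s-1/2$. Thus
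\[
\tilde E_s'+2\mathtt m\,\||D|^{\frac14}T_\beta z_2\|_{L^2}^2\leq K\tilde E_s+2\,{\rm Re}\,(\tilde A_s(u)F,\tilde A_s(u)u).
\]
By \eqref{ell}, $\tilde E_{s+1/4}\leq C\|z_2\|^2_{H^{s+1/4}}+\tilde E_s\leq C\big(\||D|^{1/4}T_\beta z_2\|_{L^2}^2+\tilde E_s\big)$. Since $\mathtt m\geq C^{-1}$, we get \eqref{en2}.
\end{proof}

We record the consequence of \eqref{en1} which will be used most often. If $u$ is a regular solution of
\begin{equation}\label{theta}
\del_tu=\theta(t)X(u)-(0,P)
\end{equation}
which satisfies \eqref{R} on $[0,t]$, then Gronwall's lemma gives, for all $s\geq s_0$,
\begin{equation}\label{apriori}
\NN_s(t)\leq C\exp\Big(C\int_0^t\big(1+\pp^2+\|P\|_{H^{s_0}}\big)dt'\Big)\Big(\NN_s(0)+\int_0^t\|P\|_{H^s}dt'\Big).
\end{equation}

\section{Local existence and stability}

\begin{prop}[{\bf Local existence and smoothing}]\label{lwp}
\begin{itemize}
\item[(i)] Let $u_0\in\OO^\infty$ and $P\in C^0([0,T];C^\infty)$. Then \eqref{X} has a unique maximal regular solution with $u(0)=u_0$. It can be continued as long as $\pp$ stays bounded and \eqref{R} holds for some fixed $R$.
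\item[(ii)] Let $d=1$, $s\geq s_1$ and $u_0\in\OO^s$. There are $T_0>0$ and a solution $u\in C^0([0,T_0];\OO^s)$ of \eqref{X} with $u(0)=u_0$ and $P=2\chi|D|^{1/2}\psi$, such that $u(t)\in\OO^\infty$ for $0<t\leq T_0$.
\end{itemize}
\end{prop}

\begin{proof}
In both cases we add $\nu\Delta u$, $0<\nu\leq1$, to the right hand side. The other terms lose $3/2<2$ derivatives, so the new system is semi-linear parabolic. By Duhamel's formula it has a local solution $u^\nu$, continuous in $\OO^s$ and regular for $t>0$. This solution continues as long as its norm is bounded and the surface stays away from the bottom. In case (i), $s\geq s_1$ is arbitrary.

Let $y_r$ be the energy $E_r$ of $u^\nu$ in case (i), and $\tilde E_r$ in case (ii). Fix $\delta,R>0$ such that \eqref{R} holds in the ball $\|u-u_0\|_{s_0}\leq\delta$. In this ball $y_r$ is equivalent to $\|u^\nu\|_r^2$. Consider the times up to which
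\begin{equation}\label{boot}
\|u^\nu-u_0\|_{s_0}\leq\delta,\qquad y_{s_1}\leq y_{s_1}(0)+1 .
\end{equation}
For these times $\|\nu\Delta u^\nu\|_{s_0}$ and $\|\del_tu^\nu\|_{s_0}$ are bounded uniformly in $\nu$. We apply Theorem \ref{reg}, and treat the viscous term by \eqref{equiv}. For $t>0$ and all $r\geq s_1$ we obtain
\begin{equation}\label{yr}
y_r'\leq K_r(y_r+1)\quad\text{in case (i)},\qquad y_r'+K_r^{-1}y_{r+\frac14}\leq K_ry_r\quad\text{in case (ii)},
\end{equation}
with $K_r$ independent of $\nu$. Taking $r=s_1$, we see that \eqref{boot} persists up to a time $T_0>0$ which depends only on $P$ and on bounds for $\|u_0\|_{s_1}$ and $(\hh+\min\eta_0)^{-1}$. Taking $r=s$, we see that $u^\nu$ exists on $[0,T_0]$ and is bounded in $\HH^s$, while $\del_tu^\nu$ is bounded in $\HH^{s-2}$. By Ascoli's theorem a sequence $u^\nu$, with $\nu\to0$, converges in $C^0([0,T_0];\HH^{s-1})$ to a solution $u$ which is bounded in $\HH^s$.

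In case (i) the bounds hold for every $s$, so $u$ is regular. Uniqueness is Lemma \ref{uniq}. The continuation criterion follows from \eqref{apriori} with $s=s_1$ and from the description of $T_0$.

In case (ii), inequality \eqref{yr} also bounds $\int_0^{T_0}y_{s+1/4}\,dt$. Hence, given $\tau>0$, there is a time in $(0,\tau)$ at which $y_{s+1/4}\leq K/\tau$. Starting from that time, \eqref{yr} with $r=s+1/4$ bounds $y_{s+1/4}$ and $\int y_{s+1/2}\,dt$ on $[\tau,T_0]$. By iteration, $u^\nu$ is bounded in $L^\infty(\tau,T_0;\HH^r)$ for all $\tau>0$ and all $r$, uniformly in $\nu$. So $u$ is regular for $t>0$.

It remains to check continuity at $t=0$. We have $y_s(t)\leq e^{K_st}y_s(0)$. By weak convergence and the continuity of $\tilde A_s(\cdot)$, the limit $u$ satisfies the same inequality. Hence
\[
\limsup_{t\to0}\|\tilde A_s(u_0)u(t)\|_{L^2}\leq\|\tilde A_s(u_0)u_0\|_{L^2}.
\]
Now $\|\tilde A_s(u_0)\cdot\|_{L^2}$ is an equivalent Hilbert norm on $\HH^s$, and $u(t)\rightharpoonup u_0$ weakly in $\HH^s$. Therefore the convergence is strong.
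\end{proof}

Item (i) extends to \eqref{theta} when $\theta$ is piecewise constant and $P$ is piecewise continuous with values in $C^\infty$. Indeed, where $\theta>0$ one rescales the time, and where $\theta=0$ one integrates $P$.

\begin{prop}[{\bf Stability}]\label{stab}
Let $u$ be a regular solution of \eqref{theta} on $[0,T]$, with $\theta$ constant and equal to $0$ or $1$, and $P\in C^0([0,T];C^\infty)$. Let $\theta_n:[0,T]\to[0,2]$ be piecewise constant, and let $P_n$ be piecewise continuous with values in $C^\infty$ and bounded in $L^\infty(0,T;H^k)$ for every $k$. Assume that $\theta_n\to\theta$ and $P_n\to P$ in the sense of distributions, and that $u_{0,n}\to u(0)$ in $\OO^\infty$. Then, for large $n$, the solution $u_n$ of \eqref{theta} with data $\theta_n,P_n,u_{0,n}$ exists on $[0,T]$, and $u_n\to u$ in $C^0([0,T];\HH^k)$ for every $k$.
\end{prop}

\begin{proof}
Fix $\delta,R>0$ such that \eqref{R} holds for all states within distance $\delta$ of $u([0,T])$ in $\HH^{s_0}$. Let $t_n$ be the first time at which $\|u_n-u\|_{s_0}=\delta$, and $t_n:=T$ if there is none. By the continuation criterion $u_n$ exists on $[0,t_n]$. By \eqref{apriori} and the equation, $u_n$ and $\del_tu_n$ are bounded there in every $\HH^k$, uniformly in $n$.

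Extend $u_n$ by a constant after $t_n$. From any subsequence we can extract another one such that $t_n\to t_*$ and $u_n\to\tilde u$ in every $C^0([0,T];\HH^k)$. Then $X(u_n)\to X(\tilde u)$ uniformly, and we can pass to the limit in
\[
u_n(t)=u_{0,n}+\int_0^t\big(\theta_nX(u_n)-(0,P_n)\big)dt',\qquad t<t_* .
\]
So $\tilde u$ and $u$ solve the same problem on $[0,t_*]$. They coincide, by Lemma \ref{uniq} if $\theta=1$ and trivially if $\theta=0$. In particular $\|u_n(t_n)-u(t_n)\|_{s_0}\to0$, so that $t_n=T$ for large $n$. Since the first subsequence was arbitrary, the proposition follows.
\end{proof}

The next limit is singular, because the initial velocity is unbounded. It is here that the precise form of \eqref{apriori} is needed.

\begin{prop}[{\bf Free motion with a large velocity}]\label{kick}
Let $(\eta_0,\psi_0)\in\OO^\infty$ and $\varphi\in C^\infty(\T^d;\R)$. For small $\e>0$, the free solution $u^\e$ with initial datum $(\eta_0,\psi_0+\varphi/\e)$ exists on $[0,\e^2]$, and
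\[
u^\e(\e^2)-(0,\varphi/\e)\longrightarrow\big(\eta_0,\ \psi_0+Q(\eta_0,\varphi)\big)\qquad\text{in }\OO^\infty\ \text{ as }\e\to0 .
\]
\end{prop}

\begin{proof}
Write $u^\e=(\eta,\psi)$. Here $O(\e^j)$ denotes a function whose $H^k$ norm is at most $K_k\e^j$ for every $k$, with $K_k$ independent of $\e$ and $t$. Fix $\delta,R>0$ such that $\|\eta-\eta_0\|_{H^{s_0}}\leq\delta$ implies \eqref{R}. Let $[0,t_\e]\subset[0,\e^2]$ be the largest interval on which
\begin{equation}\label{boot2}
\|\eta-\eta_0\|_{H^{s_0}}\leq\delta,\qquad\|\psi-\psi(0)\|_{H^{s_0}}\leq1/\e .
\end{equation}
The solution exists on this interval by Proposition \ref{lwp}(i). There $\pp\leq K/\e$, so $\int_0^{t_\e}\pp^2dt\leq K^2$. Since $\NN_s(0)\leq K_s/\e$, estimate \eqref{apriori} gives $\NN_s\leq K_s/\e$ for every $s\geq s_0$.

We improve this bound by using the equations. By \eqref{rem} we have $\del_t\eta=O(\e^{-2})$, hence $\eta=O(1)$. The first inequality of \eqref{psiU} then gives $\psi=O(\e^{-1})$. Since $G(\eta)\psi$ is linear and $Q(\eta,\psi)$ is quadratic in $\psi$, Proposition \ref{DN}(i) yields $\del_t\eta=O(\e^{-1})$ and $\del_t\psi=O(\e^{-2})$. Integrating in time,
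\[
\eta=\eta_0+O(\e),\qquad \psi=\psi(0)+O(1),\qquad\e\psi=\varphi+O(\e).
\]
For small $\e$ both inequalities in \eqref{boot2} are thus strict, and $t_\e=\e^2$. Finally
\[
\e^2\del_t\psi=Q(\eta,\e\psi)+\e^2(\kappa(\eta)-g\eta)=Q(\eta_0,\varphi)+O(\e),
\]
and we integrate over $[0,\e^2]$.
\end{proof}

\section{Global controllability}

In this section $\omega\subset\T^d$ is any nonempty open set, and all functions are real valued.

\begin{de}[{\bf Reachable states}]\label{dereach}
Let $u,v\in\OO^\infty$ and $\tau\geq0$. We write $u\reach{\tau}v$ if there are positive times $\tau_n\to\tau$, pressures $P_n\in C_c^\infty((0,\tau_n)\times\omega)$ and constants $c_n$ such that the solution $u_n$ of \eqref{X} with pressure $P_n$ and datum $u$ exists on $[0,\tau_n]$, and $u_n(\tau_n)+(0,c_n)\to v$ in $\OO^\infty$.
\end{de}

\begin{lemma}\label{rules}
\begin{itemize}
\item[(i)] If $u$ is a free regular solution on $[0,\tau]$, $\tau>0$, then $u(0)\reach{\tau}u(\tau)$.
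\item[(ii)] If $u\reach{\tau_j}v_j$, $\tau_j\to\tau$ and $v_j\to v$ in $\OO^\infty$, then $u\reach{\tau}v$.
\item[(iii)] If $u\reach{\tau}v$ and $v\reach{\tau'}w$, then $u\reach{\tau+\tau'}w$.
\item[(iv)] For all $u\in\OO^\infty$ and $\varphi\in C_c^\infty(\omega)$ one has $u\reach{0}u+(0,\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) take $P_n=0$. Item (ii) is a diagonal argument, since $\OO^\infty$ is metrizable.

For (iii), fix an open neighborhood of $w$ and a pressure which drives $v$ into it, up to a constant, in a time close to $\tau'$. By Proposition \ref{stab} this pressure does the same for all data in a neighborhood of $v$. We first drive $u$ into the latter neighborhood, up to a constant, in a time close to $\tau$. Constants added to $\psi$ do not affect the evolution, so the two pressures can be applied one after the other.

For (iv), take $\alpha\in C_c^\infty(0,1)$ with $\int\alpha=1$, and solve $\del_tv_n=n^{-1}X(v_n)+(0,\alpha(t)\varphi)$, $v_n(0)=u$. By Proposition \ref{stab} with $\theta=0$, the solution exists on $[0,1]$ for large $n$, and $v_n(1)\to u+(0,\varphi)$. The function $v_n(nt)$ solves \eqref{X} on $[0,1/n]$ with the pressure $-n\,\alpha(nt)\varphi$.
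\end{proof}

We now remove the restriction on the support in item (iv).

\begin{prop}[{\bf Control of the velocity}]\label{velocity}
For all $u\in\OO^\infty$ and $f\in C^\infty(\T^d)$ one has $u\reach{0}u+(0,f)$.
\end{prop}

\begin{proof}
Fix the surface $\eta$. Let $\mathcal T$ be the set of those $f\in C^\infty(\T^d)$ such that $(\eta,\psi)\reach{0}(\eta,\psi+f)$ for every smooth $\psi$. By Lemma \ref{rules}, $\mathcal T$ is closed in $C^\infty$, is stable under addition, and contains $C_c^\infty(\omega)$. By Definition \ref{dereach} it also contains the constants.

Let $\varphi\in C_c^\infty(\omega)$, and let $u^\e$ be the solution of Proposition \ref{kick} with $(\eta_0,\psi_0)=(\eta,\psi)$. By Lemma \ref{rules}(i) and (iv),
\[
(\eta,\psi)\reach{0}(\eta,\psi+\varphi/\e)\reach{\e^2}u^\e(\e^2)\reach{0}u^\e(\e^2)-(0,\varphi/\e).
\]
We let $\e\to0$ and use Proposition \ref{kick} and Lemma \ref{rules}(ii), (iii). This shows that $Q(\eta,\varphi)\in\mathcal T$.

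Choose a nonempty open set $O\subset\omega$ and $\rho\in C^\infty(\T^d)$ such that $\rho=0$ on $O$ and $1-\rho\in C_c^\infty(\omega)$. Any smooth function $f$ differs from $\rho^2f$ by an element of $C_c^\infty(\omega)$, so
\begin{equation}\label{cut}
f\in\mathcal T\quad\Longleftrightarrow\quad\rho^2f\in\mathcal T .
\end{equation}
If $\varphi\in C_c^\infty(O)$, then $\rho\nabla\varphi=0$. By \eqref{Q} and \eqref{cut},
\[
\frac{(\rho\,G(\eta)\varphi)^2}{2(1+|\nabla\eta|^2)}=\rho^2Q(\eta,\varphi)\in\mathcal T .
\]
Now let $f$ be smooth and choose $c\in\R$ with $f+c>0$. By Lemma \ref{runge} there are $\varphi_n\in C_c^\infty(O)$ such that
\[
\rho\,G(\eta)\varphi_n\longrightarrow\rho\,\sqrt{2(1+|\nabla\eta|^2)(f+c)}\qquad\text{in }C^\infty(\T^d).
\]
Since $\mathcal T$ is closed, $\rho^2(f+c)\in\mathcal T$. Hence $f+c\in\mathcal T$ by \eqref{cut}, and $f\in\mathcal T$.
\end{proof}

\begin{prop}[{\bf Control of the surface}]\label{surface}
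For all $u_0,u_1\in\OO^\infty$ and $\tau>0$ one has $u_0\reach{\tau}u_1$.
\end{prop}

\begin{proof}
Write $u_j=(\eta_j,\psi_j)$. For $t\in[0,\tau]$ define $u=(\eta,\psi)$ by
\[
\eta(t):=\eta_0+\frac t\tau(\eta_1-\eta_0),\qquad\psi(t):=G(\eta(t))^{-1}\,\frac{\eta_1-\eta_0}{\tau}.
\]
We have $\min\eta(t)>-\hh$ by convexity, and $\eta_1-\eta_0$ has zero mean. So $u$ is well defined and smooth in $(t,x)$, by Proposition \ref{DN}(i), (ii). It satisfies the first equation of \eqref{WW}. The second equation defines a smooth pressure $P$, which in general is not supported in $\omega$.

Divide $[0,\tau]$ into $n$ equal intervals. Let $\theta_n:=2$ on the first half of each of them and $\theta_n:=0$ on the second half, and let $P_n:=(2-\theta_n)P$. Then $\theta_n\to1$ and $P_n\to P$ in the sense of distributions. By Proposition \ref{stab}, for large $n$ the corresponding solution $v_n$ of \eqref{theta} with $v_n(0)=u(0)$ exists on $[0,\tau]$, and $v_n(\tau)\to u(\tau)$.

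On each first half, $v_n$ runs through a free solution of duration $\tau/n$. On each second half, the surface does not move and a smooth function is added to the potential. Hence $u(0)\reach{\tau}v_n(\tau)$, by Lemma \ref{rules}(i), (iii) and Proposition \ref{velocity}. By Lemma \ref{rules}(ii), $u(0)\reach{\tau}u(\tau)$. Finally $u_0\reach{0}u(0)$ and $u(\tau)\reach{0}u_1$, again by Proposition \ref{velocity}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
It only remains to make the time exactly equal to $T$. By Proposition \ref{lwp}(i) and \eqref{rev}, there is $\tau\in(0,T)$ such that the free solution $v$ with $v(0)=u_1$ exists on $[-\tau,\tau]$. By Proposition \ref{surface}, $u_0\reach{T-\tau}v(-\tau)$. Let $\tau_n,P_n,c_n$ be as in Definition \ref{dereach}, and extend $P_n$ by zero. Since $T-\tau_n\to\tau$, Proposition \ref{stab} shows that for large $n$ the corresponding solution $w_n$ exists on $[0,T]$, and that $w_n(T)+(0,c_n)\to v(0)=u_1$ in $\OO^\infty$. Smoothness in time follows from the equation.
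\end{proof}

For the exact results we quote the small data theorem, proved in \cite{ABH} for $d=1$ and in \cite{Zhu} for all $d\geq1$. When $d=1$, Hypothesis \ref{gcc} holds for every nonempty open set.

\begin{theo}[{\bf Small data} \cite{ABH}, \cite{Zhu}]\label{small}
Assume Hypothesis \ref{gcc} and let $\tau>0$. For every $s$ large enough there is $\delta>0$ with the following property. If $v\in\HH^s$ and $\|v\|_s<\delta$, there is $P\in C^0([0,\tau];H^s)$, supported in $[0,\tau]\times\omega$, such that \eqref{WW} has a solution $u\in C^0([0,\tau];\OO^s)$ with $u(0)=v$ and $u(\tau)\equiv0$.
\end{theo}

\begin{proof}[{\bf Proof of Theorems \ref{main1} and \ref{main3}}]
Take $s\geq s_1$ large enough for Theorem \ref{small} with $\tau=T/4$, and let $\delta$ be the corresponding radius. We first drive $u_0$ to rest in time $T/2$.

In the case of Theorem \ref{main1} we apply Proposition \ref{lwp}(ii) on an interval $[0,t_1]$ with $0<t_1<T/4$. The pressure $2\chi|D|^{1/2}\psi$ belongs to $C^0([0,t_1];H^{s-\frac12})$ and is supported in $\omega$, and $u(t_1)\in\OO^\infty$. In the case of Theorem \ref{main3} the datum is already smooth, and we set $t_1:=0$. On $[t_1,T/4]$ we use Theorem \ref{main2} with target $0$, so that $\|u(T/4)+(0,c)\|_s<\delta$ for some $c$. On $[T/4,T/2]$ we use the pressure given by Theorem \ref{small} for $v=u(T/4)+(0,c)$. Then $u(T/2)\equiv0$.

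In the same way we drive $(\eta_1,-\psi_1)$ to rest in time $T/2$, where $u_1=(\eta_1,\psi_1)$. By \eqref{rev} this gives a controlled solution on $[T/2,T]$ which goes from rest to $u_1$. We add a constant to its potential so that the two solutions agree at $t=T/2$, and we join them. The resulting $u$ belongs to $C^0([0,T];\OO^s)$ and satisfies $u(0)=u_0$ and $u(T)\equiv u_1$. The pressure is supported in $\omega$ and is piecewise continuous with values in $H^{s-\frac12}$, and in $H^s$ if $t_1=0$. Uniqueness follows from Lemma \ref{uniq}.
\end{proof}

\end{document}
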